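\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hh}{\hat h}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}

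\title{Small points of polarized dynamical systems over $p$-adic Lie extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider points of small canonical height for a polarized endomorphism of a projective variety of any dimension, over a $p$-adic Lie extension $L$ of a number field whose Lie algebra is spanned by inertia above $p$. Assume that the endomorphism has good reduction above $p$ and weight prime to $p$. If the Lie algebra is perfect, we prove that only finitely many points of bounded degree over $L$ have sufficiently small height. In particular, only finitely many are preperiodic. For an arbitrary Lie algebra, small $L$-points can be Zariski dense only if the system is related to a commutative algebraic group. The proof turns the powers of one element of inertia into an algebraic action of $\Q_p/\Z_p$.
\end{abstract}

\maketitle
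\tableofcontents

\section{Introduction}

By Northcott's theorem, an endomorphism of projective space of degree at least two has finitely many preperiodic points over a number field. Over an infinite extension this can fail, as roots of unity and torsion points of elliptic curves show. One would like to know for which fields it remains true, and whether algebraic groups account for the failures. We begin with the setting and the known cases.

\begin{defi}
A \emph{polarized dynamical system} of weight $q\geq 2$ over a number field $K$ is a triple $(X,f,H)$, where $X$ is a projective $K$-variety, $f$ is an endomorphism of $X$, and $H$ is an ample line bundle with $f^*H\cong H^{\otimes q}$. Its \emph{canonical height} is
\[\hh(x)=\lim_{n\to\infty}q^{-n}h_H(f^n(x)).\]
\end{defi}

The function $\hh$ is non-negative, satisfies $\hh\circ f=q\hh$, and vanishes exactly at the preperiodic points \cite{CS93}. The basic result over an infinite extension concerns the cyclotomic closure.

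\begin{theorem}[\cite{DZ07}]
If a polynomial $f\in K[z]$ of degree $d\geq2$ has infinitely many preperiodic points in $K(\mu_\infty)$, then it is conjugate to $z^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial.
\end{theorem}

Ji, Xie and Zhang extended this to regular polynomial endomorphisms of affine space \cite{JXZ25}. Looper asked which endomorphisms of $\PP^N$ have finitely many preperiodic points over $K^{\mathrm{ab}}$ \cite[Question 1.3]{Loo21}. Abelian extensions have since been treated by Ferraguti and Pagano \cite{FP26}, who obtain a gap for the canonical heights of rational maps, and by Ji, Song and Xie \cite{JSX26}, who study abelian points in backward orbits. For totally $p$-adic fields see Pottmeyer \cite{Pot15}.

The next fields to consider are those cut out by Galois representations. Here the literature is mostly about the Weil height. Habegger proved a gap for the Weil and N\'eron--Tate heights over the torsion field of an elliptic curve over $\Q$ \cite{Hab13}. Conti and Terracini \cite{CT25} and Conti, Piras and Terracini \cite{CPT26} used Sen's ramification theorem to bound the Weil height from below in $p$-adic Lie extensions generated by inertia. These arguments rely on the group law. The question we address is what happens over such an extension for a general polarized system, in any dimension.

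\begin{notation}\label{not:main}
Let $(X,f,H)$ be a polarized system of weight $q$ over $K$. Let $L/K$ be a Galois extension whose group $G$ is a $p$-adic Lie group, with Lie algebra $\fg$.
\begin{itemize}
\item A finite place $v$ of $K$ is \emph{good} if $v\nmid q$ and the system extends to a flat projective $\cO_{K_v}$-scheme $\cX$, with an endomorphism $f$ and an ample line bundle $\mathcal H$ such that $f^*\mathcal H\cong\mathcal H^{\otimes q}$. All but finitely many places are good.
\item Condition $(\mathrm I)$ is that $\fg$ is spanned by the Lie algebras of the inertia groups $I_w\subset G$, where $w\mid p$ runs over the places of $L$ lying over good places of $K$.
\item The field $L$ is \emph{torsion-finite} if $\cG(L')[p^\infty]$ is finite whenever $L'/L$ is finite and $\cG$ is $\Gm$ or an abelian variety over $L'$. This holds if $\fg=[\fg,\fg]$; see Lemma \ref{lem:perfect}.
\end{itemize}
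\end{notation}

Our main theorem is the following.

\begin{theorem}\label{thm:finite}
Assume $(\mathrm I)$. Suppose that $\fg=[\fg,\fg]$, or more generally that $L$ is torsion-finite. Then for every $D\geq1$ there is $\varepsilon>0$ such that the set
\[\{x\in X(\Kb):\ [L(x):L]\leq D,\ \hh(x)<\varepsilon\}\]
is finite. In particular $f$ has finitely many preperiodic points of degree at most $D$ over $L$, and $\hh$ is bounded away from zero on the other points of degree at most $D$.
\end{theorem}

The subspace of $\fg$ in condition $(\mathrm I)$ is an ideal. So for a simple Lie algebra one place suffices.

\begin{cor}\label{cor:simple}
If $\fg$ is simple and $L/K$ is infinitely ramified at some good place above $p$, then the conclusion of Theorem \ref{thm:finite} holds.
\end{cor}

\begin{example}
Let $A/K$ be an abelian variety whose $p$-adic Galois image is open in $\mathrm{GSp}_{2\dim A}(\Z_p)$, and let $L$ be the field of definition of all its cyclic subgroups of $p$-power order. Or let $L/\Q$ be cut out by the projective $p$-adic representation of the modular form $\Delta$. In both cases $\fg$ is simple. Inertia above $p$ is infinite, because the Hodge--Tate weights are not all equal. So Corollary \ref{cor:simple} applies to every polarized system with a good place above $p$. No supersingular prime, and no place of finite local degree in $L$, is needed.
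\end{example}

Some condition on torsion is necessary, as the squaring map over $K(\mu_{p^\infty})$ shows. Without one we obtain a constraint on the system.

\begin{defi}\label{def:exc}
Suppose that $X$ is geometrically irreducible. The system is \emph{exceptional} if over $\Kb$ there are a normal irreducible variety $Y$, a finite surjection $\pi:Y\to X$ and an endomorphism $g$ of $Y$ with $\pi\circ g=f^m\circ\pi$ for some $m\geq 1$, such that one of the following holds.
\begin{itemize}
\item[(i)] Infinitely many automorphisms of $Y$ commute with an iterate of $g$, where the iterate may depend on the automorphism.
\item[(ii)] There are a non-constant rational map $a:Y\dashrightarrow\cG$, where $\cG$ is $\Gm$ or an abelian variety, and an endomorphism $\phi$ of $\cG$ with $a\circ g=\phi\circ a$.
\end{itemize}
\end{defi}

Power maps, Chebyshev polynomials and Latt\`es maps are examples.

\begin{theorem}\label{thm:dense}
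Assume $(\mathrm I)$, and let $X$ be geometrically irreducible of positive dimension. Suppose that $\{x\in X(L):\hh(x)<\varepsilon\}$ is Zariski dense for every $\varepsilon>0$. Then the system is exceptional, and $L$ is not torsion-finite.
\end{theorem}

\begin{cor}\label{cor:nonexc}
Assume $(\mathrm I)$. If no periodic subvariety of positive dimension of $X_{\Kb}$ is exceptional, then $\{x\in X(L):\hh(x)<\varepsilon\}$ is finite for some $\varepsilon>0$.
\end{cor}

For instance, this applies to $L=K(A[p^\infty])$ with $A$ as above, as soon as some place above $p$ is good.

Here is the idea of the proof of Theorem \ref{thm:dense}. Given a generic sequence of small points $x_i\in X(L)$, we find one element $\tau$ of an inertia group whose orbit on $x_i$ has length $p^{m_i}$, within a bounded factor of the largest possible. The tuples
\[\bigl(\tau^{p^{m_i}b}x_i\bigr)_{b\in p^{-k}\Z/\Z}\]
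may be assumed generic in a subvariety $W_k\subset X^{p^k}$. On $W_k$ the Galois action has become algebraic, since it permutes the coordinates. Sen's theorem makes these coordinates congruent to one another, with a precision independent of $i$. Together with equidistribution this gives the next statement. A finite cover of $X$ is called \emph{invariant} if it is isomorphic to its normalized pullback by $f$.

\begin{theorem}[Theorem \ref{thm:W}]
Each $W_k$ is finite over $X$, and its normalization is a component of an invariant cover.
\end{theorem}

If the degrees of the $W_k$ are bounded, then $\Q_p/\Z_p$ acts on a single projective variety over $L$, and this yields both conclusions. The degrees need not be bounded, however. For that case we prove a purely geometric result.

\begin{theorem}[Theorem \ref{thm:covers} and Proposition \ref{prop:growth}]
For a polarized endomorphism of a normal variety, the Galois group of the tower of all invariant covers is virtually nilpotent. If this group is infinite, then the system satisfies {\rm(ii)} of Definition \ref{def:exc}.
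\end{theorem}

The small points can then be sent to $\Gm$ or to an abelian variety, where the group law is available.

\begin{remark}
\begin{itemize}
\item For a given system, finitely many primes $p$ have no good place above them, and we prove nothing for those primes. Good reduction is used in Lemma \ref{lem:close}, and the condition $v\nmid q$ in Lemma \ref{lem:inj}. Also, being exceptional is only a necessary condition for density.
\item The use of a deep ramification group to bound heights goes back to Amoroso and Dvornicich \cite{AD00} and Amoroso and Zannier \cite{AZ00}. Its combination with Sen's theorem is in \cite{CT25,CPT26}, and Proposition \ref{prop:groups} is a variant of that argument. Equidistribution on products and invariant Zariski closures appear in the work on abelian points; see \cite{FP26,Zha26}.
\item Proposition \ref{prop:growth} is modelled on the argument of Franks, Shub and Gromov for expanding maps \cite{Gro81}. A polarized map is expanding only on average, and we use a length--area estimate instead. For related structure results on fundamental groups under further geometric hypotheses, see \cite{NZ10,MYY24}.
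\end{itemize}
\end{remark}

\textbf{Outline}. Section 2 chooses $\tau$, proves the congruence, and treats $\Gm$ and abelian varieties. Section 3 is about invariant covers and does not depend on Section 2. Section 4 constructs the $W_k$ and proves the theorems above.
\vspace{0.2cm}

\textbf{Notations and conventions}. A sequence of points of an irreducible variety over $\Kb$ is \emph{generic} if each proper closed subset contains only finitely many terms. It is \emph{small} if its heights tend to $0$. There are only countably many closed subsets. Hence if the points of height less than $\varepsilon$ in some set are Zariski dense for every $\varepsilon>0$, that set contains a generic small sequence.

We let $f$ act diagonally on powers of $X$, where $\hh$ is the sum of the heights of the coordinates. On $\Gm$ we write $\hh$ for the Weil height, and on an abelian variety for the N\'eron--Tate height of a symmetric very ample line bundle. The chordal distance on $\PP^M(\C_p)$ is
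\[d(x,y)=\frac{\max_{i,j}|x_iy_j-x_jy_i|}{\max_i|x_i|\,\max_j|y_j|}.\]

Replacing $(K,L)$ by $(K',LK')$, with $K'/K$ finite, preserves $\fg$, condition $(\mathrm I)$, and whether $L$ is torsion-finite. We do this freely. After any such enlargement we also replace $K$ by a finite subextension of $L$ so that $G$ is a uniform pro-$p$ group. Let $\Lambda\subset\fg$ be its Lie lattice, and put
\[G_n=\exp(p^n\Lambda),\qquad K_n=L^{G_n}.\]
Then $[G_a,G_b]\subset G_{a+b}$, and for $a\leq n\leq 2a$ the logarithm is a group isomorphism $G_a/G_n\cong p^a\Lambda/p^n\Lambda$ \cite{DDMS99}.

\section{Ramification in $p$-adic Lie towers}

\subsection{Choosing an element of inertia}
The \emph{level} of an element of a discrete $G$-set is the least $n$ such that $G_n$ fixes it.

\begin{lemma}\label{lem:tau}
Assume $(\mathrm I)$. Let $(x_i)$ be a sequence in a discrete $G$-set, with levels $n_i\to\infty$. After passing to a subsequence, there are a place $w\mid p$ of $L$ over a good place $v$, an element $\tau\in I_w$ and an integer $e\geq 1$ such that the $\tau$-orbit of $x_i$ has length $p^{m_i}$ with $m_i>n_i-e$.
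\end{lemma}
\begin{proof}
Choose elements $\tau_1,\dots,\tau_s$ of inertia groups as in $(\mathrm I)$ whose logarithms span $\fg$. Choose $e\geq1$ with $p^{e-1}\Lambda\subset\sum_j\Z_p\log\tau_j$. For $n\geq2e$, the subgroup of $G_{n-e}/G_n\cong p^{n-e}\Lambda/p^n\Lambda$ generated by the $\tau_j^{p^{n-e}}$ contains $G_{n-1}/G_n$. So an element of level $n$ is moved by some $\tau_j^{p^{n-e}}$. One index $j$ works for infinitely many $i$.
\end{proof}

\begin{notation}\label{not:sigma}
In this situation fix an embedding $\Kb\subset\C_p$ inducing $w$, and write $I=I_w$. Let $\breve K\subset\C_p$ be the completed maximal unramified extension of $K_v$, and put $M_n=\breve KK_n$. Put
\[B_k=p^{-k}\Z/\Z,\qquad B=\bigcup_kB_k\cong\Q_p/\Z_p.\]
For $b\in B_k$, represented in $[0,1)$, and $i$ large, put $\sigma_i^b=\tau^{p^{m_i}b}$ and $x_i^b=\sigma_i^bx_i$. For fixed $k$ and all large $i$ the following hold.
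\begin{itemize}
\item[(a)] The $x_i^b$, $b\in B_k$, are distinct, and $\sigma_i^cx_i^b=x_i^{b+c}$.
\item[(b)] We have $\sigma_i^b\in I\cap G_{n_i-e-k}$. In particular $\sigma_i^b$ commutes with $G_{e+k}$ modulo $G_{n_i}$.
\end{itemize}
\end{notation}

\subsection{A uniform congruence}
The only input from ramification theory is the following.

\begin{theorem}[Sen \cite{Sen72}]\label{thm:sen}
Let $F$ be a complete discretely valued field of characteristic $0$, with perfect residue field of characteristic $p$ and absolute ramification index $e_F$. Suppose that the group $I$ of a totally ramified Galois extension of $F$ is a $p$-adic Lie group of positive dimension. Let $(I_n)$ be a Lie filtration and $(I^u)$ the upper ramification filtration. Then there is $c>0$ such that $I^{ne_F+c}\subset I_n\subset I^{ne_F-c}$ for all large $n$.
\end{theorem}

\begin{lemma}\label{lem:cong}
For all $s,D\geq1$ there is $\delta<1$ with the following property. Let $n$ be large, let $\sigma\in I\cap G_{n-s}$, and let $M\subset\C_p$ be an extension of $M_n$ of degree at most $D$. Then $\sigma|_{M_n}$ extends to a $\breve K$-embedding $\tilde\sigma:M\to\C_p$ such that
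\[|\tilde\sigma y-y|\leq\delta|y|\qquad\text{for all }y\in M.\]
\end{lemma}
\begin{proof}
First let $M=M_n$. Apply Theorem \ref{thm:sen} with $F=\breve K$ and $I_n=I\cap G_n$. Then $\sigma\in I^u$ for $u=(n-s)e_F-c$. Choose an integer $s'$ with $(s'-s)e_F\geq2c+1$, so that $I^t\subset I_{n-s'}$ for $t\geq u-1$. The Herbrand function of $M_n/\breve K$ satisfies
\[\psi(u)=\int_0^u[I:I^tI_n]\,dt\geq[I:I_{n-s'}].\]
Now $\sigma$ lies in the lower ramification group of index $\psi(u)$, and $M_n/\breve K$ has ramification index $[I:I_n]$. Hence for $y\in M_n^\times$,
\[v_{\breve K}(\sigma y/y-1)\geq\frac{\psi(u)}{[I:I_n]}\geq\frac1{[I_{n-s'}:I_n]}\geq p^{-s'\dim G}.\]
This settles the case $M=M_n$, with some constant $\delta_0<1$.

In general $M/M_n$ is totally ramified, say of degree $d$. Let $\varpi$ be a uniformizer of $M$, and let $T^d+\sum_{j<d}a_jT^j$ be its minimal polynomial $P$ over $M_n$. Since $|a_j|\leq|\varpi|^d$, we have $|P^\sigma(\varpi)|\leq\delta_0|\varpi|^d$. So $P^\sigma$ has a root $\varpi'$ with $|\varpi'-\varpi|\leq\delta_0^{1/d}|\varpi|$. Define $\tilde\sigma$ by $\varpi\mapsto\varpi'$. An element $y=\sum_{j<d}c_j\varpi^j$, with $c_j\in M_n$, has $|y|=\max_j|c_j\varpi^j|$. Therefore $\delta=\delta_0^{1/D}$ works.
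\end{proof}

\subsection{Small points on algebraic groups}

\begin{prop}\label{prop:groups}
Assume $(\mathrm I)$. Let $\cG$ be $\Gm$ or an abelian variety over $K$, with no condition on its reduction. Suppose that $\cG(\Kb)$ contains a small sequence of distinct points $P_i$ of degree at most $D$ over $L$. Then $L$ is not torsion-finite.
\end{prop}
\begin{proof}
We write $\cG$ additively, and enlarge $K$ so that $\cG$ is semistable. Let $\Omega_i$ be the $\Gal(\Kb/L)$-orbit of $P_i$. Such orbits form a discrete $G$-set. If $n_i$ is the level of $\Omega_i$, then $[K_{n_i}(P_i):K_{n_i}]\leq D$, so $n_i\to\infty$ by Northcott's theorem. Apply Lemma \ref{lem:tau} and Notation \ref{not:sigma} to $(\Omega_i)$. Fix $k$, and take $\delta$ from Lemma \ref{lem:cong} with $s=e+k$.

Let $\cG^0$ be the semiabelian model of $\cG$ over $\cO_{\breve K}$. Let $\cG(\delta)\subset\cG^0(\cO_{\C_p})$ be the kernel of reduction modulo the ideal $\{|z|\leq\delta\}$. For $M$ and $\tilde\sigma$ as in Lemma \ref{lem:cong}, we have
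\begin{equation}\label{eq:formal}
\tilde\sigma P-P\in\cG(\delta)\qquad\text{for all }P\in\cG(M).
\end{equation}
Indeed, this is clear for a split torus, and for points of $\cG^0(\cO_M)$. If $\cG$ is an abelian variety, Raynaud's uniformization \cite{BL91} shows that $\cG(M)$ is generated by $\cG^0(\cO_M)$ and the image of $T(M)$. Here $T$ is a split torus over $\breve K$ whose formal completion maps to that of $\cG^0$. This proves \eqref{eq:formal}.

Let $b\in B_k$ and $\gamma\in\Gal(\Kb/K_{e+k})$. Apply \eqref{eq:formal} to $\gamma P_i$ and $\sigma=\sigma_i^b$. The point $\tilde\sigma\gamma P_i$ lies in $\sigma_i^b\gamma\Omega_i$, which equals $\gamma\Omega_i^b$ by (b). So $\gamma(P'-P_i)\in\cG(\delta)$ for some $P'\in\Omega_i^b$ depending on $\gamma$. As $|\Omega_i^b|\leq D$, there is a single $P_i^b\in\Omega_i^b$ such that a proportion at least
\[\theta=\frac1{D\,[K_{e+k}:K]}\]
of the $K$-conjugates of $Q_i^b=P_i^b-P_i$ lie in $\cG(\delta)$.

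The set $p^t\cG(\delta)$ lies within chordal distance $\rho_t$ of the origin, where $\rho_t\to0$ as $t\to\infty$. If $p^tQ_i^b\neq0$, Liouville's inequality gives
\[\hh(p^tQ_i^b)\geq\frac{\theta}{[K:\Q]}\log\frac1{\rho_t}-C,\]
where $C$ depends only on the projective embedding of $\cG$. Fix $t$ so that the right side is positive. Since $\hh(Q_i^b)\to0$, we get $p^tQ_i^b=0$ for large $i$.

The orbits $\Omega_i^b$ are disjoint by (a). So the $Q_i^b$ are $p^k$ distinct points of $\cG[p^\infty]$, each of degree at most $D^2$ over $L$. As $k$ is arbitrary, there are infinitely many such points. The image of $\Gal(\Kb/L)$ in $\Aut(T_p\cG)$ is topologically finitely generated, so it has finitely many open subgroups of index at most $D^2$. Hence all these points are defined over one finite extension of $L$.
\end{proof}

\begin{lemma}\label{lem:perfect}
If $\fg=[\fg,\fg]$, then $L$ is torsion-finite.
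\end{lemma}
\begin{proof}
After enlarging $K$, it is enough to show that $V=(V_p\cG)^{\Gal(\Kb/L)}$ vanishes for $\cG$ defined over $K$. The determinant of $V$ is a character of $G$, and it has finite order because $\fg$ is perfect. At almost every place, all Frobenius eigenvalues on $V_p\cG$ have complex absolute value greater than $1$. So $V=0$.
\end{proof}

\section{Invariant covers}

In this section $(X,f,H)$ is a polarized system over $\Kb\subset\C$, with $X$ normal and irreducible of dimension $r\geq1$. The map $f$ is finite of degree $q^r$. A \emph{cover} is the normalization of $X$ in a finite \'etale algebra over its function field. We write $f^*Y$ for the normalized pullback of a cover $Y$, so that $Y$ is invariant if $f^*Y\cong Y$. A connected invariant cover $\pi:Y\to X$ carries an endomorphism $g$ with $\pi\circ g=f\circ\pi$, polarized by $\pi^*H$.

\begin{theorem}\label{thm:covers}
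Suppose that the components of invariant covers have unbounded degree. Then there are a connected invariant cover $Y$ with endomorphism $g$, an integer $m\geq1$, a non-constant rational map $a:Y\dashrightarrow\cG$ to $\Gm$ or an abelian variety, an endomorphism $\phi$ of $\cG$ and a constant $c>0$ such that
\[a\circ g^m=\phi\circ a,\qquad \hh(\phi^jP)\geq c\,q^{mj}\,\hh(P)\quad\text{for all }j\geq0,\ P\in\cG(\Kb).\]
\end{theorem}

We first bound the branch locus, and then the growth of the monodromy group.

\subsection{The branch locus}
The monodromy group of $f^*Y$ is a subgroup of that of $Y$. If $Y$ is invariant, the two have the same order and so coincide. It follows that the Galois closure of an invariant cover is invariant. Disjoint unions of invariant covers are also invariant. Thus the connected Galois invariant covers form a directed system. Let $\Gamma$ be the inverse limit of their Galois groups.

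For such a cover $Y$ and a prime divisor $E\subset X$, let $e_Y(E)$ be the ramification index of $Y$ over $E$. Let $e_f(E)$ be the ramification index of $f$ along $E$. Abhyankar's lemma and the isomorphism $f^*Y\cong Y$ give
\begin{equation}\label{eq:abh}
e_Y(E)=\frac{e_Y(f(E))}{\gcd\bigl(e_Y(f(E)),\,e_f(E)\bigr)}.
\end{equation}

\begin{lemma}\label{lem:branch}
Only finitely many prime divisors ramify in some invariant cover. The union $\Sigma$ of those for which $e_Y(E)$ is unbounded as $Y$ varies satisfies $f^{-1}(\Sigma)=\Sigma$.
\end{lemma}
\begin{proof}
Let $\Delta_Y$ be the reduced branch divisor of $Y$, and put $R=\sum_E(e_f(E)-1)E$. By \eqref{eq:abh}, a component $E$ of $f^*\Delta_Y$ with $e_f(E)=1$ lies in $\Delta_Y$. For the other components $e_f(E)\leq2(e_f(E)-1)$. Hence $f^*\Delta_Y\leq\Delta_Y+2R$. Intersecting with $H^{r-1}$ gives
\[(q-1)\,\Delta_Y\cdot H^{r-1}\leq2R\cdot H^{r-1}.\]
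Since the system of covers is directed, the first claim follows. By \eqref{eq:abh}, $e_Y(E)$ is unbounded if and only if $e_Y(f(E))$ is, which is the second claim.
\end{proof}

Let $U$ be the complement of these finitely many divisors in the smooth locus of $X$. By purity every invariant cover is \'etale over $U$. Let $\Pi$ be the image of $\pi_1(U(\C))$ in $\Gamma$. It is finitely generated and dense.

\subsection{Growth of the monodromy group}

\begin{prop}\label{prop:growth}
The group $\Pi$ has polynomial growth. Consequently $\Gamma$ has an open nilpotent subgroup.
\end{prop}
\begin{proof}
By Gromov's theorem \cite{Gro81}, a finitely generated group of polynomial growth has a nilpotent subgroup of finite index. So the second claim follows from the first by taking closures.

We may assume that $H$ is very ample. Let $\omega$ be the restriction to $X(\C)$ of the Fubini--Study form; lengths are measured with $\omega$. Put $d=\int\omega^r$ and $D_n=q^{rn}$. The measures $D_n^{-1}(f^{n*}\omega)^r$ converge weakly to a measure $\mu$ which gives no mass to proper subvarieties \cite[Section 3]{Zha06}. Let $Z_n$ be a proper Zariski closed subset of $X$ which contains $X\setminus U$ and $f^n(X\setminus U)$, and over whose complement $f^n$ is \'etale.

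\textbf{Step 1.} We show that inverse branches contract on average. For $y\notin Z_n$ put
\[u_n(y)=\frac1{D_n}\sum_{f^n(x)=y}\bigl\|(df^n_x)^{-1}\bigr\|.\]
A local inverse branch $\beta$ of $f^n$ satisfies $\|d\beta\|^2\omega^r\leq r\,\beta^*\omega\wedge\omega^{r-1}$. Summing over the branches and changing variables, we get
\[\int u_n^2\,\omega^r\leq\frac r{D_n}\int\omega\wedge(f^{n*}\omega)^{r-1}=r\,d\,q^{-n}.\]
By the Cauchy--Schwarz inequality, $\int u_n\,\omega^r\leq\sqrt r\,d\,q^{-n/2}$.

\textbf{Step 2.} We choose loops with short preimages. Fix smooth loops $\gamma_1,\dots,\gamma_s$, based at $z$, which generate $\pi_1(U(\C),z)$. Take finitely many compactly supported vector fields on $U(\C)$ which span the real tangent space at each point of these loops. Composing their flows gives diffeomorphisms $\Phi_t$ isotopic to the identity, with $t$ in a small closed Euclidean ball $T$, such that $t\mapsto\Phi_t(y)$ is a submersion for each $y$ on the loops. Give $T$ the normalized Lebesgue measure. Its image under $t\mapsto\Phi_t(y)$ is at most $C_0\omega^r$, with $C_0$ independent of $y$.

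Choose a closed neighbourhood $N$ of $(X\setminus U)(\C)$ with $C_0\mu(N)<1/8$. Since $Z_n$ has real codimension at least two, the loops $\Phi_t\gamma_j$ avoid $Z_n$ for almost every $t$. For such $t$ put
\[\lambda_n(t)=\frac1{D_n}\sum_j\operatorname{length}\bigl(f^{-n}(\Phi_t\gamma_j)\bigr),\qquad
\nu_n(t)=\frac{\#\bigl(f^{-n}(\Phi_tz)\cap N\bigr)}{D_n}.\]
Here the length of a preimage means the total length of the $D_n$ lifts. Step 1 gives $\int_T\lambda_n\leq C_1q^{-n/2}$, with $C_1$ independent of $n$. For large $n$ we also have
\[\int_T\nu_n\leq\frac{C_0}{D_n}\int_N(f^{n*}\omega)^r<\frac18.\]
By Markov's inequality, for each large $n$ there is $t$ with $\lambda_n(t)\leq2C_1q^{-n/2}$ and $\nu_n(t)\leq1/2$. Fix such a $t$.

\textbf{Step 3.} We count words. The complement of $N$ is relatively compact in $U(\C)$. So there is $\eta>0$, independent of $n$, such that the geodesic ball of radius $2\eta$ about any point outside $N$ is a contractible subset of $U(\C)$.

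Let $\gamma$ be a word of length $\ell\leq\eta q^{n/2}/(4C_1)$ in the loops $\Phi_t\gamma_j$ and their inverses. Each letter permutes the fibre $f^{-n}(\Phi_tz)$, so the $D_n$ lifts of $\gamma$ have total length at most $\ell D_n\lambda_n(t)$. At least $D_n/2$ of them start outside $N$. One of those has length at most $2\ell\lambda_n(t)\leq\eta$. Attach to $\gamma$ the initial and final points of such a lift.

Suppose that the same pair is attached to $\gamma$ and $\gamma'$. The two lifts form a loop inside a contractible subset of $U(\C)$. This loop has trivial monodromy on every invariant cover $Y$, and hence on $f^{n*}Y\cong Y$. So its image under $f^n$ has trivial monodromy on $Y$. In other words, $\gamma=\gamma'$ in $\Pi$.

Thus for all large $n$, the ball of radius $\eta q^{n/2}/(4C_1)$ in $\Pi$ has at most $D_n^2=q^{2rn}$ elements. The ball of radius $\ell$ therefore has $O(\ell^{4r})$ elements.
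\end{proof}

\subsection{Constructing the map to a group}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
By hypothesis $\Gamma$ is infinite. By Proposition \ref{prop:growth} there is a connected Galois invariant cover $\pi:Y\to X$ such that $\Gamma_Y=\ker(\Gamma\to\Gal(Y/X))$ is nilpotent. An infinite, topologically finitely generated, nilpotent profinite group has infinite abelianization.

Consider the inertia groups in $\Gamma_Y^{\mathrm{ab}}$ of the prime divisors of $Y$ not lying over $\Sigma$. By Lemma \ref{lem:branch} they are finite, and almost all are trivial. So the quotient of $\Gamma_Y^{\mathrm{ab}}$ by them is still infinite. By purity it is a quotient of the \'etale fundamental group of $Y^0=Y_{\mathrm{reg}}\setminus\pi^{-1}(\Sigma)$. Hence $H^1(Y^0(\C),\Z)\neq0$. Let $\tilde Y\to Y$ be a projective resolution which is an isomorphism over $Y^0$, such that $\tilde Y\setminus Y^0$ is a divisor with components $E_j$. We have an exact sequence
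\[0\to H^1(\tilde Y,\Z)\to H^1(Y^0,\Z)\to\bigoplus_j\Z E_j\to H^2(\tilde Y,\Z).\]

Suppose first that $H^1(\tilde Y,\Z)=0$. Then $\operatorname{Pic}\tilde Y$ injects into $H^2(\tilde Y,\Z)$, so a non-zero combination of the $E_j$ is principal. This gives a non-constant unit $a$ on $Y^0$. Its divisor on the normal variety $Y$ is supported on $\pi^{-1}(\Sigma)$, and this set equals its own preimage under $g$. So for some $m$, each of its components $E$ satisfies $g^{-m}(E)=E$. Comparing degrees gives $g^{m*}E=q^mE$. Hence $a\circ g^m$ is a constant multiple of $a^{q^m}$, and we can rescale $a$ to make the constant $1$. We take $\cG=\Gm$ and $\phi(z)=z^{q^m}$.

Otherwise the Albanese variety $\cG$ of $\tilde Y$ is non-zero. Let $a$ be the Albanese map. There is a morphism $\phi:\cG\to\cG$ with $a\circ g=\phi\circ a$. Following Serre \cite{Ser60}, let $\omega$ be a Fubini--Study form on $Y$ for a power of $\pi^*H$, and consider the positive definite Hermitian form
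\[\|\alpha\|^2=\sqrt{-1}\int_{\tilde Y}\alpha\wedge\overline\alpha\wedge\omega^{r-1}\]
on $H^0(\tilde Y,\Omega^1)=H^0(\cG,\Omega^1)$. The map $g$ has degree $q^r$, and $g^*\omega$ is cohomologous to $q\omega$ on $\tilde Y$. Therefore $\|\phi^*\alpha\|^2=q\|\alpha\|^2$.

In particular $1$ is not an eigenvalue of $\phi^*$, so $\phi$ has a fixed point. Taking it as the origin makes $\phi$ an endomorphism. Since $q^{-1/2}d\phi$ preserves a Hermitian norm, there is $c>0$ such that the real class $\phi^{j*}\Theta-cq^j\Theta$ is ample for all $j\geq0$, where $\Theta$ is the class defining $\hh$. This gives the height inequality, with $m=1$.
\end{proof}

\section{From Galois conjugates to automorphisms}

\subsection{Varieties of conjugates}
In this subsection we assume the hypotheses of Theorem \ref{thm:dense}. Replacing $X$ by its normalization, we assume that $X$ is normal. Put $r=\dim X$.

By the reduced fibre theorem \cite{BLR95}, after a finite extension of $K$ the normalization of each of the models $\cX$ at the good places above $p$ has geometrically reduced special fibre. The endomorphism and the polarization lift to the normalization. We use these models from now on.

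Choose a generic small sequence $(x_i)$ in $X(L)$. Its levels tend to infinity by Northcott's theorem. Apply Lemma \ref{lem:tau} and Notation \ref{not:sigma}, and let $\cX\subset\PP^M_{\cO_{K_v}}$ be the model at the resulting place $v$. Put
\[\mathbf x_{i,k}=(x_i^b)_{b\in B_k}\in X^{B_k}(L).\]
By Noetherian induction and a diagonal argument, we may assume that for each $k$ the $\mathbf x_{i,k}$ with $i$ large form a generic sequence in an irreducible subvariety $W_k\subset X_{\Kb}^{B_k}$. Being a Zariski closure of $L$-points, $W_k$ is defined over $L$. The projections $W_{k+1}\to W_k$ are surjective, and $W_0=X$.

\begin{theorem}\label{thm:W}
For every $k$ the following hold.
\begin{itemize}
\item[(1)] $W_k$ is stable under the action of $B_k$ by translation of the indices, and this action is faithful.
\item[(2)] $W_k$ is finite over $X$ and periodic under $f$.
\item[(3)] The normalization of $W_k$ is a component of an invariant cover.
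\end{itemize}
\end{theorem}

The proof needs two lemmas. Fix $k$, and take $\delta$ from Lemma \ref{lem:cong} with $s=e+k$ and $D=1$. Call a point of $X^{B_k}(\Kb)$ \emph{close} if, in each of its conjugates over $K_{e+k}$, any two coordinates are at chordal distance at most $\delta$.

For large $i$ and all $j\geq0$, the point $f^j(\mathbf x_{i,k})$ is close. Indeed, by (b) its conjugate under $\gamma\in G_{e+k}$ is $(\sigma_i^by)_b$ with $y=\gamma f^j(x_i)\in X(K_{n_i})$, and Lemma \ref{lem:cong} gives $d(\sigma_i^by,y)\leq\delta$.

We use equidistribution in the following form.

\begin{theorem}[\cite{CL06,Yua08}]\label{thm:equi}
Let $V$ be a geometrically irreducible subvariety of a polarized system over a number field $K'$, and let $(y_i)$ be a generic small sequence in $V$. For any embedding $K'\subset\C_p$, the $\Gal(\Kb/K')$-orbits of the $y_i$ equidistribute on the Berkovich space $V_{\C_p}^{\mathrm{an}}$ to the measure attached to the canonical metric. If this metric comes from an ample line bundle on a model $\mathcal V$ of $V$, then the measure has finite support, and every generic point of the geometric special fibre of $\mathcal V$ is the reduction of a point in the support.
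\end{theorem}

\begin{lemma}\label{lem:close}
Let $V\subset X_{\Kb}^{B_k}$ be irreducible. Suppose that the close points of height less than $\varepsilon$ are Zariski dense in $V$ for every $\varepsilon>0$. Then all coordinates of any point of $V(\C_p)$ have the same reduction, and each coordinate projection $V\to X$ is finite.
\end{lemma}
\begin{proof}
Let $K'\supset K_{e+k}$ be a number field over which $V$ is defined. Let $\mathcal V$ be the closure of $V$ in the base change of $\cX^{B_k}$ to the valuation ring of the completion of $K'$ in $\C_p$. Since $v$ is good, the canonical metric is, up to a constant factor, the metric of this model.

Apply Theorem \ref{thm:equi} to a generic small sequence of close points. The chordal distance between two coordinates is a continuous function on $V_{\C_p}^{\mathrm{an}}$. It is at most $\delta$ on all the Galois orbits, hence on the support of the limit measure. As $\delta<1$, the generic points of the special fibre of $\mathcal V$ lie on the diagonal. So the whole special fibre does, as a set. This is the first claim.

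The proper morphism from $\mathcal V$ to the base change of $\cX$ thus has finite fibres over the special fibre. By upper semicontinuity of fibre dimension all its fibres are finite, so it is finite.
\end{proof}

\begin{lemma}\label{lem:inj}
There is a dense open subset $O$ of the geometric special fibre of $\cX$ with the following property. If $y,y'\in X(\C_p)$ reduce to the same point of $O$ and $f(y)=f(y')$, then $y=y'$.
\end{lemma}
\begin{proof}
The reduction $\bar f$ is finite and surjective, so it permutes the components of the geometric special fibre. These have dimension $r$. If $\bar f^m$ fixes each of them, it has degree $q^{rm}$ on each, and this is prime to $p$. Hence $\bar f$ is separable on every component. The special fibre is reduced, so $\bar f$ is unramified on a dense open subset $O$. Then $f:\cX\to\cX$ is unramified at the points of $O$. Two $\cO_{\C_p}$-points which have the same reduction and the same image under an unramified morphism are equal.
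\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W}]
The variety $W_k$ is defined over some $K_n$. For $c\in B_k$ and $i$ large we have $\sigma_i^c\in G_n$, so $\sigma_i^c(\mathbf x_{i,k})\in W_k$. By (a) this point is the translate of $\mathbf x_{i,k}$ by $c$. Hence $W_k$ is stable under $B_k$. The action is faithful because the coordinates of $\mathbf x_{i,k}$ are distinct. This proves (1).

Put $V_j=f^j(W_k)$, and let $V$ be the Zariski closure of $\bigcup_jV_j$. For every $\varepsilon>0$, close points of height less than $\varepsilon$ are dense in each $V_j$, and hence in each component of $V$. By Lemma \ref{lem:close}, every component of $V$ is finite over $X$ under the coordinate $b=0$. Each $V_j$ surjects onto $X$, so it is a component of $V$. Therefore the $V_j$ are finite over $X$, and there are only finitely many of them.

Let $X'\subset X(\C_p)$ be the set of points $x$ with reduction in $O$ such that all the $V_j\to X$ are \'etale over both $x$ and $f(x)$. It is non-empty and open in the $p$-adic topology, hence Zariski dense. For $x\in X'$, Lemma \ref{lem:close} says that every coordinate of every point of the fibre $V_x$ has the same reduction as $x$. By Lemma \ref{lem:inj},
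\begin{equation}\label{eq:inj}
f\text{ is injective on }V_x\qquad\text{for }x\in X'.
\end{equation}
In particular $f$ embeds $(V_j)_x$ in $(V_{j+1})_{f(x)}$. So the degree of $V_j$ over $X$ is non-decreasing in $j$.

Along the cycle formed by the periodic $V_j$, this degree must be constant, and so these embeddings are bijections. For periodic $V_j$, the natural map $V_j\to X\times_{f,X}V_{j+1}$ is therefore an isomorphism over the generic point of $X$. Hence the disjoint union of the normalizations of the periodic $V_j$ is an invariant cover.

It remains to see that $V_0$ is periodic. Suppose that $V_{j+1}$ is periodic, and let $V'$ be its predecessor in the cycle. For $x\in X'$, each point of $(V_j)_x$ has the same image under $f$ as some point of $V'_x$. By \eqref{eq:inj} it lies in $V'$. Thus $V_j=V'$ is periodic. Descending induction on $j$ completes the proof of (2) and (3).
\end{proof}

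\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
We keep the notation of the previous subsection, and distinguish two cases.

\textbf{Case 1.} The degrees of the $W_k$ over $X$ are bounded. Then there is $k_0$ such that $W_k\to W_{k_0}$ is finite and birational for all $k\geq k_0$. These varieties have a common normalization $Y$, defined over $L$. The projections $W_{k+1}\to W_k$ are $B_k$-equivariant. So by Theorem \ref{thm:W}(1), the group $B$ acts faithfully on $Y$ by automorphisms defined over $L$.

Let $g$ be the endomorphism of $Y$ induced by an iterate of $f$ preserving $W_{k_0}$. A further iterate preserves $W_k$ and commutes with $B_k$. So each element of $B$ commutes with an iterate of $g$, and Definition \ref{def:exc}(i) holds.

A divisible group has no non-trivial homomorphism to $\mathrm{GL}_n(\Z)$. Hence $B$ fixes the numerical class of an ample line bundle on $Y$. The automorphisms fixing this class form a group scheme of finite type, since their graphs have a fixed Hilbert polynomial. The Zariski closure $J$ of $B$ in it is a commutative algebraic group over $L$. It is connected, because $B$ is divisible.

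By Chevalley's theorem, $J$ is an extension of an abelian variety over $L$ by the product of a torus and a vector group. If $B$ has non-trivial image in the abelian variety, this image is an infinite group of $L$-rational points of $p$-power order. Otherwise $B$ lies in the torus, and a finite extension of $L$ splitting the torus contains $\mu_{p^\infty}$. In both cases $L$ is not torsion-finite.

\textbf{Case 2.} The degrees are unbounded. By Theorem \ref{thm:W}(3), Theorem \ref{thm:covers} applies. It provides $Y,g,m,a,\cG,\phi$ and $c$, so Definition \ref{def:exc}(ii) holds. Enlarge $K$ so that all of these are defined over $K$.

Choose $y_i\in Y(\Kb)$ above $x_i$. The $y_i$ form a generic small sequence of bounded degree over $L$. There is a constant $C$ such that $\hh(a(y))\leq C\hh(y)+C$ on a dense open subset of $Y$. For fixed $j$ and large $i$, genericity gives
\[c\,q^{mj}\,\hh(a(y_i))\leq\hh\bigl(a(g^{mj}y_i)\bigr)\leq Cq^{mj}\,\hh(y_i)+C.\]
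Letting first $i$ and then $j$ tend to infinity, we get $\hh(a(y_i))\to0$. Since $a$ is non-constant, the sequence $a(y_i)$ takes each value only finitely often. By Proposition \ref{prop:groups}, $L$ is not torsion-finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite} and Corollary \ref{cor:nonexc}]
Let $Z_\varepsilon\subset X_{\Kb}$ be the Zariski closure of $\{x\in X(L):\hh(x)<\varepsilon\}$. By Noetherianity, $Z_\varepsilon$ equals a fixed closed set $Z$ for all small $\varepsilon$. Since $f(Z_{\varepsilon/q})\subset Z_\varepsilon$, we have $f(Z)\subset Z$.

Suppose that $Z$ is infinite. As $f$ is finite, it maps components of $Z$ of maximal dimension to such components. So one of them, $Z'$, is preserved by an iterate of $f$. Enlarge $K$ so that $Z'$ is defined over $K$. Good places remain good for the restricted system, as one sees by taking the closure of $Z'$ in the model. Theorem \ref{thm:dense} now shows that $Z'$ is exceptional and that $L$ is not torsion-finite. This proves Corollary \ref{cor:nonexc}. Together with Lemma \ref{lem:perfect}, it also proves Theorem \ref{thm:finite} for $D=1$.

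For general $D$, consider the symmetric powers $\operatorname{Sym}^dX$ with $d\leq D$. A power of $H\boxtimes\dots\boxtimes H$ descends to $\operatorname{Sym}^dX$ and makes it a polarized system of weight $q$. Good places remain good, with model $\cX^d/S_d$. A point $x$ of degree $d$ over $L$ determines an $L$-point of $\operatorname{Sym}^dX$, namely the cycle of its conjugates over $L$. This assignment is finite-to-one, and the canonical height of the cycle is a fixed multiple of $\hh(x)$. So the theorem follows from the case $D=1$ applied to these symmetric powers.
\end{proof}

\end{document}
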